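\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,framed,algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sg}{\mathtt{Sg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\bA}{\mathbf{A}}

\title{A Dichotomy for Differentially Private Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many parties each hold a secret system of constraints on $n$ shared variables, and the systems have a common solution. We show that for every tractable finite constraint language, a polynomial-time algorithm satisfies all but $\mathrm{poly}(n)/\eps$ of the parties under pure $\eps$-differential privacy. For every other language the task is NP-hard even without privacy. The proof has two parts. The first is a black-box reduction from private to non-private solving, valid whenever the constraints have a polynomial Helly number. It also applies to linear programming. The second is a Helly theorem: the subalgebras of the $n$-th power of a finite idempotent algebra have Helly number polynomial in $n$ if the algebra is Taylor, and at least $2^n$ otherwise.
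\end{abstract}

\section{Introduction}

Suppose that $m$ parties must agree on the values of variables $x=(x_1,\dots,x_n)$, and that each party has requirements it wants to keep secret. Party $j$ may use auxiliary variables $y_j$ of its own, so the problem is to satisfy
\[
\left\{
\begin{aligned}
&\exists y_1:\ C_{1,1}(x,y_1)\wedge C_{1,2}(x,y_1)\wedge\cdots\\[-1mm]
&\qquad\vdots\\[-1mm]
&\exists y_m:\ C_{m,1}(x,y_m)\wedge C_{m,2}(x,y_m)\wedge\cdots
\end{aligned}
\right.
\]
Each $C_{j,i}$ applies a relation from a fixed finite set $\Gamma$, the \emph{constraint language}, to some of the variables. We call each line a \emph{record}. A linear equation in $n$ variables over a finite field is a record built from three-variable equations. Other examples are a Horn clause of any length, a whole linear system, and a whole 2-CNF formula.

An algorithm that protects each record by differential privacy (DP) must be allowed to violate some records, even when the input is satisfiable. The number it violates is its \emph{loss}. Over a fixed finite domain, the exponential mechanism \cite{MT07} has loss $O(n/\eps)$ for every language, but it takes exponential time. Kaplan, Mansour, Moran, Stemmer and Tur \cite{KMMST} achieved polynomial loss in polynomial time for linear equations and for linear inequalities. Their algorithms rely on matroids and on convex geometry, which most constraint languages do not offer.
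\begin{framed}
\begin{center}
\emph{Which constraint satisfaction problems remain tractable under differential privacy?}
\end{center}
\end{framed}
For finite languages on finite domains, we prove that all the tractable ones do. The dichotomy of Bulatov \cite{Bul17} and Zhuk \cite{Zhu20} therefore holds for private algorithms, with the same boundary.

\subsection*{Problem Descriptions}

A dataset is a finite sequence of records. Two datasets are \emph{neighbors} if one arises from the other by inserting a record. An algorithm is $(\eps,\delta)$-DP if its output distributions $P,Q$ on any two neighbors satisfy $P(E)\le e^\eps Q(E)+\delta$ for every event $E$. It is $\eps$-DP if this holds with $\delta=0$. Privacy is required on all inputs, satisfiable or not. Throughout, $\eps\in(0,1]$ is the privacy parameter and $\beta\in(0,1)$ is the failure probability. Algorithms may toss coins of any rational bias.

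As in \cite{KMMST}, the task has two forms. An \emph{algebra} $\bA$ is a set $A$ with some operations, which act coordinatewise on $A^n$. The \emph{hull} $\Sg(X)$ of $X\subseteq A^n$ is the closure of $X$ under these operations. For example, the operation $x-y+z$ on a prime field gives the affine hull.

\noindent
\begin{minipage}[t]{0.52\textwidth}
\begin{framed}
\begin{center}\underline{\textbf{Primal}}\end{center}
\textbf{Input:} records over $\Gamma$ on $n$ shared variables.

\smallskip
\textbf{Output:} an assignment that violates few records, provided that some assignment violates none.
\end{framed}
\end{minipage}\hfill
\begin{minipage}[t]{0.45\textwidth}
\begin{framed}
\begin{center}\underline{\textbf{Dual}}\end{center}
\textbf{Input:} points $z_1,\dots,z_m\in A^n$, each a private record.

\smallskip
\textbf{Output:} a point of $\Sg(z_1,\dots,z_m)$.
\end{framed}
\end{minipage}

\section{Overview of Main Results}

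\subsection{From Non-Private to Private Solving (Section~\ref{sec:reduction})}

Our algorithm works for any family of constraints on $n$ variables over an alphabet of size $s$ that has two properties. First, satisfiability can be decided after the first few variables have been fixed. Second, every unsatisfiable system of this kind has an unsatisfiable subsystem of at most $h$ records. The parameter $h$ is the \emph{Helly number}. Theorem~\ref{thm:reduction} gives an $\eps$-DP algorithm that makes polynomially many calls to the decision procedure and has loss
\begin{equation}\label{eq:loss}
O\bigl(h^2n^3N^4/\eps\bigr),\qquad\text{where } N=ns+\lceil\ln(1/\beta)\rceil+3 .
\end{equation}
The loss depends neither on the number of records nor on their size. Linear inequalities in $d$ variables have Helly number $d+1$, so the same algorithm solves general linear programs under pure DP (Corollary~\ref{cor:lp}).

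Earlier efficient solvers were designed for particular problems: parities \cite{KLNRS}, linear equations over any field \cite{KMMST}, and linear programs \cite{KMMST,ENNV}. Their bounds are better than \eqref{eq:loss} in their own settings. Moran and Yan \cite{MY26} obtain a bound for equations that is linear in the dimension, without a guarantee of efficiency. The closest general framework is that of Karni and Tsfadia \cite{KT26}. They choose a solution one component at a time and restore satisfiability after each choice. Their restoration step uses the exponential mechanism, and they ask when such a scheme can be made efficient. Theorem~\ref{thm:reduction} gives an efficient scheme of this type for all families with a small Helly number.

\subsubsection*{Highlight: Repairing Satisfiability in Private}
We fix the variables one by one, testing each proposed value on a sparse random sample of the records. A value chosen this way may conflict with a few records, after which samples are less likely to be satisfiable. Making the samples sparser after every variable would lead to an exponential loss. Instead we remove the offending records.

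Each record joins a fresh sample of the others, and it may be removed if it lands in a minimal conflict. Every conflict contains a record that a good solution violates, and it has at most $h$ records in all. So the repair makes progress at a bounded cost. Each record is also removed at random with a small probability. This masks the removals well enough that the fate of all the other records reveals little about any given one.

Charging a whole conflict to one of its members is the classical approximation argument for hitting set \cite{BE81}, and sampling constraints goes back to Clarkson \cite{Cla95}. Testing satisfiability on a subsample appears in the parity learner of \cite{KLNRS}. The privacy proof uses the viewpoint of joint DP \cite{KPRU} together with R\'enyi moments \cite{Mir17}.

\subsection{Helly Numbers and the Dichotomy (Section~\ref{sec:algebra})}

The tractable languages are those that give rise to a \emph{Taylor} algebra, and their records are closed under its operations. Theorem~\ref{thm:helly} shows that for a Taylor algebra the closed subsets of $A^n$ have Helly number $n^{O(1)}$. For any other finite idempotent algebra the Helly number is at least $2^n$. To our knowledge this characterization is new.

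Combining the two theorems with the non-private algorithms of \cite{Bul17,Zhu20} gives our main result, Theorem~\ref{thm:dichotomy}. Assuming $\mathrm{NP}\ne\mathrm{RP}$,
\[
\text{$\Gamma$ has a polynomial-time $\eps$-DP solver with loss $\mathrm{poly}(n)/\eps$}
\quad\Longleftrightarrow\quad \CSP(\Gamma)\in\mathrm P .
\]
For the dual problem the same boundary appears with no complexity assumption. Under pure DP, polynomially many points suffice for Taylor algebras, and exponentially many are needed otherwise (Theorem~\ref{thm:dual}).

The difficulty lies in the unbounded size of the records. If each record is a single constraint of arity $r$, there are only $O(n^r)$ possible records, and a noisy histogram already gives polynomial loss. That argument fails even for linear equations, of which there are exponentially many. In related work, Dharangutte et al.\ \cite{DLMRVZ} study private approximation ratios for Max-CSP, and Wang and Yoshida \cite{WY26} prove stability dichotomies for Boolean CSPs.

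\subsubsection*{Highlight: Shrinking All Domains at Once}
To prove the Helly theorem, we split a long list of points into disjoint groups whose hulls share a point. We do so by repeatedly shrinking the set of values allowed in each coordinate. Each shrinking step divides the number of groups by a polynomial, so we can afford only a constant number of steps. Every step must therefore shrink all $n$ coordinates simultaneously.

We achieve this by peeling groups until they agree on a short summary, an idea taken from the stable partition of \cite{KMMST}. The Absorption Theorem of Barto and Kozik \cite{BK12} shows that short summaries suffice. Alternating between absorbing subalgebras and congruence classes follows the pattern of \cite{Zhu20}.

\subsection{Learning}
Consider a hypothesis class indexed by strings of length $n$. A labeled example defines a record, namely the set of strings whose hypotheses agree with it. If these records have the two properties above, with a polynomial-time decision procedure and polynomial $h$, then Theorem~\ref{thm:reduction} gives an efficient proper $\eps$-DP learner. Indeed, let $L$ be the loss and draw $m\ge\max\{2L,8N\}/\alpha$ examples. By a Chernoff bound and a union bound, with probability at least $1-\beta$ every hypothesis of error above $\alpha$ violates more than $L$ of them. Some restriction on the class is needed, since under cryptographic assumptions there are efficiently learnable classes with no efficient private learner \cite{BZ16}.

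\subsection{Open Questions}
Our bounds are far from tight, and the exponent in Theorem~\ref{thm:dichotomy} depends on the language. Can every tractable language be solved in polynomial time with loss $\tilde O(n/\eps)$? Is the Helly number of every Taylor algebra $O(n)$? We also do not know whether Theorem~\ref{thm:reduction} holds without the Helly assumption. Finally, our algorithm for the dual problem takes exponential time, and we leave open whether an efficient one exists.

\section{Private Solving with a Small Helly Number}\label{sec:reduction}

Let $\Sigma$ be an alphabet of size $s\ge2$. In this section a record is an encoding of a set $R\subseteq\Sigma^n$ from some family $\mathcal R$, and $x$ \emph{violates} it if $x\notin R$. Let $p$ be a string of length at most $n$. A sequence of records is \emph{$p$-satisfiable} if some $x\in\Sigma^n$ with prefix $p$ violates none of them. A \emph{solver} for $\mathcal R$ decides $p$-satisfiability. We say that $\mathcal R$ has \emph{Helly number at most $h$} if, for every $p$, every sequence that is not $p$-satisfiable has a subsequence of at most $h$ records that is not $p$-satisfiable.

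\subsection{Conflicts in Random Samples}

Records are identified by their positions, and subsequences keep their original order. We write $T+j$ for $T$ with record $j$ inserted in its place.

Define the \emph{conflict} $W_p(T)$ as follows. If $T$ is $p$-satisfiable, then $W_p(T)$ is empty. Otherwise scan $T$ in order, and drop a record whenever what remains without it is still not $p$-satisfiable. The result is a minimal subsequence that is not $p$-satisfiable, so $|W_p(T)|\le h$. Computing it takes at most $|T|+1$ solver calls.

A \emph{$q$-sample} of a sequence includes each record independently with probability $q$.

\begin{lemma}\label{lem:conflict}
Fix a prefix $p$ and a sequence $X$ of records. For $j\in X$ let $\sigma_j=\Pr[\,j\in W_p(T+j)]$, where $T$ is a $q$-sample of the other records of $X$.
\begin{enumerate}
\item $\sum_{j\in X}\sigma_j\le h/q$. The same bound holds if one fixed record from outside $X$ is inserted into every sample.
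\item If $x$ has prefix $p$ and $V$ is the set of records of $X$ that $x$ violates, then
\[\textstyle\sum_{j\in V}\sigma_j\ \ge\ \frac1q\Pr[\text{a $q$-sample of $X$ is not $p$-satisfiable}].\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $T$ is a $q$-sample of all of $X$, then $\Pr[\,j\in W_p(T)]=q\sigma_j$. Summing over $X$ gives $\E|W_p(T)|\le h$, and the same argument works with an inserted record. Summing over $V$ gives $\E|W_p(T)\cap V|$. When $T$ is not $p$-satisfiable, neither is $W_p(T)$, so $W_p(T)$ contains a record that $x$ violates.
\end{proof}

\subsection{The Private Solver}

With $N$ as in \eqref{eq:loss}, set
\[
K=4sN,\qquad \tau=40nN,\qquad \varphi=\frac1{2\tau},\qquad q=\frac1{64Nh\tau^2}.
\]
Here $\tau$ is the total number of repair rounds. Note that $n\le s^n$ and $s^ne^{-N}\le\beta/20$.

\begin{algorithm}[H]
\caption{Extend and Repair}\label{alg:main}
\textbf{Input:} a sequence of records from $\mathcal R$. \qquad \textbf{Output:} a string in $\Sigma^n$.
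\begin{enumerate}
\item Make each record \emph{active} independently with probability $\eps/2$.
\item With probability $\beta/2$, output a uniformly random string and halt.
\item Let $p$ be the empty string. Repeat $n$ times:
\begin{enumerate}
\item \emph{Extend.} Run up to $K$ trials. In each, draw a uniform letter $a$ and a $q$-sample $T$ of the active records. The trial \emph{accepts} if $T$ is $pa$-satisfiable and a fair coin shows heads. At the first acceptance, replace $p$ by $pa$ and go to (b). If no trial accepts, output a fixed string and halt.
\item \emph{Repair.} Run $40N$ rounds. In each, do the following independently for every active record $j$:
\begin{itemize}
\item Draw a $q$-sample $T$ of the other active records. \emph{Mark} $j$ if $j\in W_p(T+j)$ and a fair coin shows heads.
\item Independently, \emph{flag} $j$ with probability $\varphi$.
\end{itemize}
At the end of the round, deactivate all marked or flagged records.
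\end{enumerate}
\item Output $p$.
\end{enumerate}
\end{algorithm}

\begin{mainthm}[Private Solving from Non-Private Solving]\label{thm:reduction}
Let $\mathcal R$ have Helly number at most $h$. Algorithm~\ref{alg:main} is $\eps$-DP. On $m$ records it makes at most $nK+\tau m(m+1)$ solver calls, and its remaining work is polynomial. If the input is satisfiable, then with probability at least $1-\beta$ the output violates $O(h^2n^3N^4/\eps)$ records.
\end{mainthm}

The count of solver calls is immediate. We prove privacy first and then the loss bound.

\begin{lemma}\label{lem:core}
Steps 3 and 4, viewed as an algorithm whose input is the sequence of active records, are $(1,e^{-N})$-DP.
\end{lemma}
\begin{proof}
Let $X'=X+j^*$. The \emph{transcript} of a run consists of the letter and acceptance bit of each trial and, for each round, one bit for every active record of $X$ saying whether it was deactivated. It has no bit for $j^*$. The transcript determines the output.

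Fix in advance all the randomness used to test $j^*$ itself. For each round, this consists of its fair coin, its flag, and one sampling coin for each record of $X$. The transcript so far then determines the prefix, the active records of $X$, and whether $j^*$ is active. Given the past, the bits of a round are independent. We compare the probability $\pi$ that a bit equals $1$ on input $X$ with the corresponding probability $\pi'$ on input $X'$. They are equal when $j^*$ is inactive, so suppose it is active.

Put $\alpha=4N$. For a single bit, let $P$ and $Q$ be its two distributions in either order, and let $Z=P/Q-1$. Then $\E_QZ=0$. If $|Z|\le1/\alpha$, the inequality $e^z\le1+z+z^2$ for $|z|\le1$ gives
\begin{equation}\label{eq:moment}
\E_Q(P/Q)^\alpha\le\E_Qe^{\alpha Z}\le\exp\bigl(\alpha^2\,\E_QZ^2\bigr).
\end{equation}

\emph{Trials.} The letter is uniform in both runs. The record $j^*$ enters the sample with probability $q$ and can only destroy satisfiability, so $(1-q)\pi\le\pi'\le\pi\le1/2$. Hence $|Z|\le2q\le1/\alpha$ and $\E_QZ^2\le4q^2$. (If $\pi=0$, the bit is constant in both runs.)

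\emph{Rounds.} Let $\sigma_j$ be as in Lemma~\ref{lem:conflict} for the active records of $X$. Let $\tilde\sigma_j$ be the same quantity with $j^*$ inserted into the sample. For the bit of record $j$,
\[
\pi=\varphi+\tfrac{1-\varphi}2\,\sigma_j,\qquad
\pi'=\varphi+\tfrac{1-\varphi}2\bigl((1-q)\sigma_j+q\tilde\sigma_j\bigr).
\]
Both lie in $[\varphi,3/4]$, and they differ by at most $q|\sigma_j-\tilde\sigma_j|/2$. Therefore $|Z|\le q/(2\varphi)=q\tau\le1/\alpha$, and
\[
\E_QZ^2\le\frac{(\pi-\pi')^2}{\varphi/4}\le\frac{q^2(\sigma_j+\tilde\sigma_j)}{\varphi}.
\]
By Lemma~\ref{lem:conflict}(1), these terms sum to at most $2qh/\varphi=4qh\tau$ over one round.

\emph{Composition.} There are at most $\tau$ rounds and at most $nK\le4N^2$ trials. The bounds above hold for every history, and their total is at most
\[
4qh\tau^2+16N^2q^2\le\frac1{8N}.
\]
Now let $P$ and $Q$ be the distributions of the whole transcript, in either order. Applying \eqref{eq:moment} from the last step back to the first gives $\E_Q(P/Q)^\alpha\le e^{\alpha^2/(8N)}=e^{2N}$. By Markov's inequality,
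\[
\Pr\nolimits_P[P/Q>e]\le e^{-(\alpha-1)}\,\E_P(P/Q)^{\alpha-1}=e^{-(\alpha-1)}\,\E_Q(P/Q)^{\alpha}\le e^{1-2N}\le e^{-N}.
\]
So $P(E)\le eQ(E)+e^{-N}$ for every event $E$. Averaging over the fixed randomness of $j^*$ preserves this inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{Privacy.} Step 2 turns Lemma~\ref{lem:core} into a pure guarantee by the standard device of mixing with the uniform distribution. Let $u=\beta/(2s^n)$, so that $e^{-N}\le u$. For the output distributions $P,Q$ of Steps 3 and 4 on neighbors, and for every string $x$,
\[
(1-\tfrac\beta2)P(x)+u\ \le\ e(1-\tfrac\beta2)Q(x)+2u\ \le\ e\bigl((1-\tfrac\beta2)Q(x)+u\bigr).
\]
Thus Steps 2 to 4 are $1$-DP. An inserted record becomes active in Step 1 with probability $\eps/2$. It therefore multiplies the probability of each output by a factor between $1-\eps/2\ge e^{-\eps}$ and $1+(e-1)\eps/2\le e^\eps$.

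\smallskip
\emph{Loss.} Suppose the input is satisfiable and Step 2 does not halt. Call the state \emph{good} if a $q$-sample of the active records is $p$-satisfiable with probability at least $1/2$. The initial state is good, and deactivating records keeps a good state good. We show that an iteration of Step 3 that starts in a good state ends in one, except with small probability.

In a good state each trial accepts with probability at least $1/(4s)$. So all $K$ trials fail with probability at most $e^{-N}$. Call a letter $a$ \emph{poor} if a $q$-sample is $pa$-satisfiable with probability less than $e^{-N}/K$. A poor letter is accepted with probability at most $e^{-N}$. Suppose that neither event occurs, and let $p$ now denote the extended prefix. Write $v(x)$ for the number of active records that $x$ violates. A union bound over the strings with prefix $p$ gives $\sum_x(1-q)^{v(x)}\ge e^{-N}/K$. Hence some $x$ with prefix $p$ satisfies
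\[
q\,v(x)\le N+\ln K+n\ln s\le4N .
\]
Let $V$ be the set of active records that this $x$ violates, so $|V|\le4N/q$.

Within a round, records are marked independently. By Lemma~\ref{lem:conflict}, the expected number marked is at most $h/(2q)$. If the round starts in a state that is not good, the expected number marked in $V$ is at least $1/(4q)$. By Chernoff bounds, each of the following fails with probability at most $e^{-1/(32q)}$:
\begin{itemize}
\item[(i)] the round marks at most $h/q$ records;
\item[(ii)] if the state is not good, the round marks at least $1/(8q)$ records of $V$.
\end{itemize}
Over all $\tau$ rounds the failure probability is at most $2\tau e^{-2Nh\tau^2}\le e^{-N}$. Suppose (i) and (ii) always hold. If the state were not good after the $40N$ rounds of a repair, then it was not good at the start of any of them. In that case at least $5N/q>|V|$ distinct records of $V$ were marked, which is impossible.

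So the final state is good. The output $p$ is a complete string, and goodness means $(1-q)^{v(p)}\ge1/2$. Thus $p$ violates at most $1/q$ active records. By (i), at most $\tau h/q$ records were ever marked.

It remains to account for the records removed at random. Draw all flags in advance, and call a record \emph{safe} if it becomes active in Step 1 and none of its $\tau$ flags is set. Records are safe independently, each with probability at least $\eps/4$. Fix a string that violates $v\ge32N/\eps$ input records. By a Chernoff bound, it violates at least $\eps v/8$ safe records except with probability $e^{-N}$. A union bound gives this for all strings at once, except with probability $s^ne^{-N}$. Every safe record is either marked or still active at the end. The output therefore violates at most
\[
\max\Bigl\{\frac{32N}\eps,\ \frac8\eps\cdot\frac{\tau h+1}q\Bigr\}=O\Bigl(\frac{h^2n^3N^4}{\eps}\Bigr)
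\]
input records. The total failure probability is at most $\beta/2+(2n+1+s^n)e^{-N}\le\beta$.
\end{proof}

\section{Taylor Algebras and the Dichotomy}\label{sec:algebra}

\subsection{Algebraic Background}

An algebra is \emph{idempotent} if $f(a,\dots,a)=a$ for every operation $f$ and element $a$. A \emph{subalgebra} is a nonempty subset closed under the operations, and a \emph{term} is a composition of operations and projections. A \emph{congruence} is an equivalence relation preserved by the operations. In an idempotent algebra every singleton and every congruence class is a subalgebra. An algebra is \emph{simple} if it has exactly two congruences. A subalgebra of a product is \emph{subdirect} if it projects onto each factor.

A finite idempotent algebra is \emph{Taylor} if it has a term $w$ of arity at least two that satisfies
\[w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).\]
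This is equivalent to the original definition by \cite{MM08}.

A subalgebra $B$ of $D$ \emph{absorbs} $D$ via a term $t$ if $t$ takes a value in $B$ whenever all its arguments lie in $D$ and all but at most one lie in $B$. We call $D$ \emph{absorption-free} if no proper subalgebra absorbs it. Images and preimages under surjective homomorphisms preserve absorption, via the same term. We use two published results.

\begin{fact}[\cite{Tay77,BJ01,MM08}]\label{fact:nontaylor}
If a finite idempotent algebra is not Taylor, then it has a subalgebra $B$ and a homomorphism $\psi$ from $B$ onto an algebra on $\{0,1\}$ whose operations are all projections.
\end{fact}

\begin{fact}[Absorption Theorem \cite{BK12}]\label{fact:absorption}
Let $B$ and $C$ be finite absorption-free algebras obtained from a finite idempotent Taylor algebra by taking products, subalgebras and quotients. If $R$ is a subdirect subalgebra of $B\times C$ that is connected as a bipartite graph, then $R=B\times C$.
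\end{fact}

In the next two subsections $\bA$ is a fixed finite idempotent Taylor algebra with $|A|\ge2$. A single term witnesses every absorption between its subalgebras. Indeed, given terms $t_1$ and $t_2$, apply $t_1$ to copies of $t_2$ on disjoint sets of variables. The resulting term witnesses every absorption that $t_1$ or $t_2$ does, and there are only finitely many pairs of subalgebras. Fix such a term $t$, of arity $k\ge2$, and put
\[
\ell=(n|A|+1)^{k-1},\qquad g=\ell^{\,6(|A|-1)} .
\]

\subsection{Peeling and Short Chains}

Let $D$ be an algebra and let $\Pi$ be a family of homomorphisms defined on $D$. The \emph{summary} of a subalgebra $G$ of $D$ is the tuple of images $(\pi(G))_{\pi\in\Pi}$. Summaries are ordered by componentwise inclusion. Given a list of subalgebras, a \emph{group} is a nonempty set of its positions, and the group \emph{generates} the hull of the union of its members.

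\begin{lemma}[Peeling]\label{lem:peel}
Consider a list of at least $\ell^2M$ subalgebras of $D$. Suppose that among the summaries of the subalgebras generated by groups, every chain has at most $\ell$ members. Then there are $M$ disjoint groups that generate subalgebras with the same summary.
\end{lemma}
\begin{proof}
Form a group from any one remaining member, and add remaining members one at a time as long as some addition enlarges the summary. The group has at most $\ell$ members. Homomorphisms commute with taking hulls, so the group has the same summary as all the remaining members together. Remove the group from the list and repeat. The list is long enough to do this $\ell M$ times. The resulting summaries are non-increasing, so they take at most $\ell$ values, and one value occurs at least $M$ times.
\end{proof}

The next two lemmas are standard consequences of absorption theory. We prove them in the form we need.

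\begin{lemma}\label{lem:local}
Let $G$ be a subalgebra of $\prod_{i=1}^nE_i$, and let $B_i$ absorb $E_i$ via $t$ for every $i$. Suppose that for every set $I$ of at most $k-1$ coordinates, some $z\in G$ has $z_i\in B_i$ for all $i\in I$. Then $G$ meets $\prod_iB_i$.
\end{lemma}
\begin{proof}
We show by induction on $|I|$ that every set $I$ has such a tuple. If $|I|\ge k$, pick distinct $i_1,\dots,i_k\in I$ and take a tuple $z^{(j)}$ for each $I\setminus\{i_j\}$. In each coordinate $i\in I$, at most one of these tuples lies outside $B_i$. So $t(z^{(1)},\dots,z^{(k)})$ works for $I$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $Q_1,\dots,Q_\nu$ be simple absorption-free quotients of subalgebras of $\bA$. Every chain of subdirect subalgebras of $\prod_iQ_i$ has at most $\nu+1$ members.
\end{lemma}
\begin{proof}
First, a product $C\times C'$ of idempotent absorption-free algebras is absorption-free. Indeed, let $B$ absorb it. The projection of $B$ absorbs $C$, so it equals $C$. By idempotence each fiber $\{c':(c,c')\in B\}$ absorbs $C'$, so it equals $C'$.

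Let $R$ be subdirect, and let $R_i$ be its projection to the first $i$ coordinates, with $R_0$ a single point. We show by induction that $R_i$ is absorption-free and that one of two cases holds. Either $R_i=R_{i-1}\times Q_i$, in which case we call $i$ \emph{free}, or coordinate $i$ is a function of the earlier coordinates.

View $R_i$ as a bipartite graph between $R_{i-1}$ and $Q_i$. Having a common neighbor is a reflexive and symmetric relation on $Q_i$ that the operations preserve. Its transitive closure is therefore a congruence. If this congruence is equality, then coordinate $i$ is a function of the earlier ones, and $R_i$ is isomorphic to $R_{i-1}$. Otherwise, by simplicity, the graph is connected, and Fact~\ref{fact:absorption} gives $R_i=R_{i-1}\times Q_i$. In both cases $R_i$ is absorption-free.

It follows that $|R|=\prod_{i\text{ free}}|Q_i|$. If $R\subseteq R'$, a coordinate that is free in $R$ is not a function of the earlier ones in $R'$, so it is free in $R'$. A strict inclusion therefore strictly enlarges the set of free coordinates.
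\end{proof}

\subsection{A Helly Theorem}

A \emph{box} is a product $\prod_{i=1}^nD_i$ of subalgebras of $\bA$.

\begin{lemma}[Shrinking]\label{lem:shrink}
Consider a list of at least $\ell^6M$ points in a box $\prod_iD_i$. There are $M$ disjoint groups of these points and a box $\prod_iD_i'$ that meets the hull of every group, where $D_i'\subseteq D_i$ for all $i$, and $D_i'\ne D_i$ whenever $|D_i|>1$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:peel} three times, treating points as one-element subalgebras.

\emph{Step 1: coordinates with absorption.} Let $\Pi$ consist of the projections to sets of at most $k-1$ coordinates. A summary is then a nonempty set of partial assignments, of which there are at most $\ell$ in all. So chains have at most $\ell$ members. We obtain $\ell^4M$ disjoint groups whose hulls $G_1,G_2,\dots$ agree on all these projections. Let $E_i=\pr_iG_1\subseteq D_i$.

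We choose sets $B_i$ that absorb $E_i$ via $t$, keeping $G'=G_1\cap\prod_iB_i$ nonempty. Start with $B_i=E_i$, and visit in turn each $i$ for which $E_i$ is not absorption-free. The current $G'$ absorbs $G_1$ via $t$, so $\pr_iG'$ absorbs $E_i$ via $t$. If $\pr_iG'\ne E_i$, set $B_i=\pr_iG'$, which leaves $G'$ unchanged. If $\pr_iG'=E_i$, let $B_i$ be any proper absorbing subalgebra of $E_i$, which leaves $G'$ nonempty. At the end,
\begin{equation}\label{eq:unshrunk}
B_i=D_i\quad\text{only if $D_i$ is absorption-free.}
\end{equation}
Since $G_1$ meets $\prod_iB_i$, every $G_j$ satisfies the hypothesis of Lemma~\ref{lem:local}. Pick a point $y_j\in G_j\cap\prod_iB_i$ for each $j$.

\emph{Step 2: equal projections.} Peel the points $y_j$ using the projections to single coordinates, for which chains have at most $n|A|\le\ell$ members. We obtain $\ell^2M$ disjoint groups whose hulls $H_1,H_2,\dots$ have the same projections $F_i\subseteq B_i$. Let $I$ be the set of coordinates with $F_i=D_i$ and $|D_i|>1$. These are the coordinates that still have to shrink. If $I$ is empty, we are done with $D_i'=F_i$.

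\emph{Step 3: the remaining coordinates.} For $i\in I$, let $Q_i$ be the quotient of $D_i$ by a maximal proper congruence. It is simple, and it is absorption-free by \eqref{eq:unshrunk}. Let $\pi:\prod_iF_i\to\prod_{i\in I}Q_i$ be the natural homomorphism. Every group of the $H_j$ generates a subalgebra whose image under $\pi$ is subdirect. By Lemma~\ref{lem:chain}, chains of such images have at most $n+1\le\ell$ members. Peeling the $H_j$ with $\Pi=\{\pi\}$ gives $M$ disjoint groups with the same image.

Choose a tuple in this image. Its entries are congruence classes $D_i'\subsetneq D_i$ for $i\in I$. Put $D_i'=F_i$ for $i\notin I$. Each of the $M$ groups generates a point of $\prod_iD_i'$. Undoing the three groupings gives $M$ disjoint groups of the original points with the same property.
\end{proof}

\begin{mainthm}[Helly Dichotomy]\label{thm:helly}
Let $\bA$ be a finite idempotent algebra with $|A|\ge2$.
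\begin{enumerate}
\item Suppose $\bA$ is Taylor, and let $g=n^{O(1)}$ be as above. Any list of at least $gM$ points in $A^n$ contains $M$ disjoint groups whose hulls have a common point. Any family of subalgebras of $\bA^n$ with empty intersection has a subfamily of fewer than $2g$ members with empty intersection.
\item Suppose $\bA$ is not Taylor. Then there are $2^n$ subalgebras of $\bA^n$ with empty intersection, of which every proper subfamily has a common point.
\end{enumerate}
\end{mainthm}
\begin{proof}
For Item 1, start with the box $A^n$ and apply Lemma~\ref{lem:shrink} $|A|-1$ times. After each application, replace every group by a point of its hull in the new box. Each application shrinks every coordinate that is not yet a singleton, so the last box is a single point. This point lies in the hulls of $M$ disjoint groups of the original list.

The second assertion follows by Levi's argument \cite{Lev51}. Let $R_1,\dots,R_m$ be a minimal family with empty intersection, and suppose $m\ge2g$. Choose $z_j\in\bigcap_{i\ne j}R_i$ for each $j$. There are disjoint groups $J,J'$ of these points whose hulls share a point $z$. For each $i$, one of $J$ and $J'$ omits $z_i$, and the hull of that group lies in $R_i$. So $z$ lies in every $R_i$, a contradiction.

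For Item 2, take $B$ and $\psi$ from Fact~\ref{fact:nontaylor} and apply $\psi$ coordinatewise. Every subset of $\{0,1\}^n$ is closed under projections, so $\{x\in B^n:\psi(x)\ne y\}$ is a subalgebra for each $y\in\{0,1\}^n$. These $2^n$ subalgebras have the stated property.
\end{proof}

\subsection{Private Constraint Satisfaction}

Let $\Gamma$ be a finite language on a finite domain. An \emph{endomorphism} is a map from the domain to itself that preserves every relation of $\Gamma$. Let $A$ be a smallest image of an endomorphism. Let $\Gamma'$ consist of the relations of $\Gamma$ restricted to $A$, together with the unary relations $\{a\}$ for all $a\in A$. Let $\bA_\Gamma$ be the algebra of all operations on $A$ that preserve $\Gamma'$. It is idempotent.

\begin{fact}[\cite{BJK05,Bul17,Zhu20}]\label{fact:csp}
If $\bA_\Gamma$ is Taylor, then $\CSP(\Gamma')$ and $\CSP(\Gamma)$ are in $\mathrm P$. Otherwise $\CSP(\Gamma)$ is NP-complete.
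\end{fact}

\begin{mainthm}[Private CSP Dichotomy]\label{thm:dichotomy}
Let $\Gamma$ be a finite language on a finite domain, and consider records over $\Gamma$ of arbitrary size on $n$ shared variables.
\begin{enumerate}
\item If $\bA_\Gamma$ is Taylor, there is a polynomial-time $\eps$-DP algorithm whose output, on every satisfiable input and with probability at least $1-\beta$, violates at most $(n+\log(1/\beta))^{O(1)}/\eps$ records. The implied constants depend only on $\Gamma$.
\item Otherwise, unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm, private or not, has loss polynomial in $n$ with probability at least $2/3$.
\end{enumerate}
\end{mainthm}
\begin{proof}
For Item 1, let all variables, shared and auxiliary, range over $A$. An assignment that satisfies a record over $A$ also satisfies the original record. A satisfiable input stays satisfiable, since we can apply the endomorphism to a solution. If $|A|=1$, output the only assignment.

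Otherwise apply Theorem~\ref{thm:reduction} with $\Sigma=A$. Deciding $p$-satisfiability is an instance of $\CSP(\Gamma')$: give the records disjoint auxiliary variables, and fix the prefix with singleton relations. So Fact~\ref{fact:csp} provides a polynomial-time solver.

Conjunction and existential quantification preserve closure under the operations of $\bA_\Gamma$. Hence the assignments with prefix $p$ that satisfy a given record form a subalgebra of $\bA_\Gamma^n$, or the empty set. By Theorem~\ref{thm:helly}, the Helly number is at most $2g=n^{O(1)}$. The loss bound follows from \eqref{eq:loss}.

For Item 2, suppose an algorithm has polynomial loss $L(n)$. Given an instance of $\CSP(\Gamma)$ on $n$ variables, treat it as one record and run the algorithm on $L(n)+1$ copies. If the instance is satisfiable, then with probability at least $2/3$ the output satisfies a copy, and we can verify this. An NP-complete problem is then in RP.
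\end{proof}

\subsection{A Point in the Hull}

\begin{mainthm}[Private Point in the Hull]\label{thm:dual}
Let $\bA$ be a finite idempotent algebra with $|A|\ge2$.
\begin{enumerate}
\item If $\bA$ is Taylor, there is an $\eps$-DP algorithm (not necessarily efficient) that outputs a point in the hull of its input with probability at least $1-\beta$, given $m\ge g\lceil\frac2\eps\ln(|A|^n/\beta)\rceil$ points of $A^n$.
\item Otherwise, any $(\eps,\delta)$-DP algorithm that does so with probability at least $1/2$ on all inputs of size $m$ has $m\ge1/\bigl(2(e^\eps2^{-n}+\delta)\bigr)$.
\end{enumerate}
\end{mainthm}
\begin{proof}
For Item 1, define the \emph{depth} of $x\in A^n$ as the least number of input points whose removal leaves $x$ outside the hull of the rest. This is the analogue of Tukey depth, which is used for convex hulls in \cite{BMNS19}. Inserting a point changes the depth by at most one. So sampling $x$ with probability proportional to $\exp(\eps\cdot\mathrm{depth}(x)/2)$ is $\eps$-DP \cite{MT07}. By Theorem~\ref{thm:helly}, some point has depth at least $\lfloor m/g\rfloor$. The output has depth zero with probability at most $|A|^n e^{-\eps\lfloor m/g\rfloor/2}\le\beta$.

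For Item 2, take $B$ and $\psi$ from Fact~\ref{fact:nontaylor}. Draw independent uniform $y_1,\dots,y_m\in\{0,1\}^n$, and let the input $z_j\in B^n$ be a fixed preimage of $y_j$. Every point $x$ in the hull has $\psi(x)=y_j$ for some $j$. With $z_j$ removed from the input, the output is independent of $y_j$, so it is a preimage of $y_j$ with probability at most $2^{-n}$. With $z_j$ present, this probability is at most $e^\eps2^{-n}+\delta$. A union bound over $j$ finishes the proof.
\end{proof}

\appendix
\section{Linear Programming}

\begin{corollary}\label{cor:lp}
Consider inequalities $a_j\cdot x\le b_j$ in $d$ nonnegative real variables, with integer coefficients of absolute value at most $U\ge2$. There is a polynomial-time $\eps$-DP algorithm that, on a feasible system and with probability at least $1-\beta$, outputs $x\ge0$ violating at most $\mathrm{poly}(d,\log U,\log(1/\beta))/\eps$ inequalities.
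\end{corollary}
\begin{proof}
Let $\Delta=(dU)^d$, which bounds all determinants of order at most $d$ in the coefficients. By Cramer's rule, a feasible system has a solution in $[0,\Delta]^d$. For an integer $D\ge1$, let $C(D)$ be the set of numbers in $[0,\Delta]$ of the form $r/(Du)$, with integers $r$ and $1\le u\le\Delta$. Call a point \emph{admissible} if $x_i\in C(D_{i-1})$ for all $i$. Here $D_0=1$, and $D_i$ is $D_{i-1}$ times the reduced denominator of $D_{i-1}x_i$. Thus $D_i\le\Delta^i$.

Distinct members of $C(D_{i-1})$ differ by at least $\Delta^{-(d+1)}$. So the integer $\lfloor\Delta^{d+1}x_i\rfloor$, written in a fixed number of bits with the most significant first, is an order-preserving injective code for $x_i$. Concatenation encodes admissible points by $n=O(d^3\log(dU))$ bits. The record of an inequality is the set of codes of admissible points that satisfy it.

Fix admissible values $x_1,\dots,x_{i-1}$ and any set of inequalities. The values that $x_i$ takes on their solutions in $[0,\Delta]^d$ form a closed interval, possibly empty. Its endpoints are coordinates of vertices of a polytope whose right-hand sides are multiples of $1/D_{i-1}$. By Cramer's rule they lie in $C(D_{i-1})$. Choosing an endpoint in each coordinate in turn shows that every feasible admissible partial point extends to a feasible admissible point.

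A prefix $p$ fixes some coordinates $x_1,\dots,x_{i-1}$ and restricts $x_i$ to a run of consecutive members of $C(D_{i-1})$. Let $J$ be the interval spanned by this run. Its endpoints can be found in polynomial time by continued fractions \cite{GLS}. Let $X_p$ be the set of points of $[0,\Delta]^d$ with these fixed coordinates and with $x_i\in J$. If $p$ is a complete code, let $X_p$ be its point, and if no code extends $p$, let $X_p=\emptyset$.

If two intervals with endpoints in $C(D_{i-1})$ meet, they share a member of $C(D_{i-1})$. Hence a nonempty sequence of records is $p$-satisfiable exactly when its inequalities have a real solution in the convex set $X_p$. Linear programming provides the solver, and Helly's theorem gives $h\le d+1$. Apply Theorem~\ref{thm:reduction} and decode the result. If the result is not a code, then it violates every record, and we may output $0$ instead.
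\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BE81} R. Bar-Yehuda and S. Even. A linear-time approximation algorithm for the weighted vertex cover problem. \emph{J. Algorithms} 2, 1981.
\bibitem{BK12} L. Barto and M. Kozik. Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem. \emph{Logical Methods in Computer Science} 8(1), 2012.
\bibitem{BMNS19} A. Beimel, S. Moran, K. Nissim and U. Stemmer. Private center points and learning of halfspaces. COLT 2019.
\bibitem{Bul17} A. Bulatov. A dichotomy theorem for nonuniform CSPs. FOCS 2017.
\bibitem{BJ01} A. Bulatov and P. Jeavons. Algebraic structures in combinatorial problems. Technical report, TU Dresden, 2001.
\bibitem{BJK05} A. Bulatov, P. Jeavons and A. Krokhin. Classifying the complexity of constraints using finite algebras. \emph{SIAM J. Comput.} 34(3), 2005.
\bibitem{BZ16} M. Bun and M. Zhandry. Order-revealing encryption and the hardness of private learning. TCC 2016.
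\bibitem{Cla95} K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42(2), 1995.
\bibitem{DLMRVZ} P. Dharangutte, J. Liu, P. Manurangsi, A. Rafiey, P. Vanajopath and Z. Zou. The price of privacy for approximating Max-CSP. arXiv:2602.09273, 2026.
\bibitem{ENNV} A. Ene, H. L. Nguyen, T. D. Nguyen and A. Vladu. Solving linear programs with differential privacy. arXiv:2507.10946, 2025.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{KMMST} H. Kaplan, Y. Mansour, S. Moran, U. Stemmer and N. Tur. On differentially private linear algebra. STOC 2025; arXiv:2411.03087.
\bibitem{KT26} D. Karni and E. Tsfadia. Private component-by-component learning. arXiv:2610.05102, 2026.
\bibitem{KLNRS} S. Kasiviswanathan, H. Lee, K. Nissim, S. Raskhodnikova and A. Smith. What can we learn privately? \emph{SIAM J. Comput.} 40(3), 2011.
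\bibitem{KPRU} M. Kearns, M. Pai, A. Roth and J. Ullman. Mechanism design in large games: incentives and privacy. ITCS 2014.
\bibitem{Lev51} F. W. Levi. On Helly's theorem and the axioms of convexity. \emph{J. Indian Math. Soc.} 15, 1951.
\bibitem{MM08} M. Mar\'oti and R. McKenzie. Existence theorems for weakly symmetric operations. \emph{Algebra Universalis} 59, 2008.
\bibitem{MT07} F. McSherry and K. Talwar. Mechanism design via differential privacy. FOCS 2007.
\bibitem{Mir17} I. Mironov. R\'enyi differential privacy. CSF 2017.
\bibitem{MY26} S. Moran and C. Yan. Nearly linear private learning of Littlestone classes. arXiv:2610.23160, 2026.
\bibitem{Tay77} W. Taylor. Varieties obeying homotopy laws. \emph{Canad. J. Math.} 29, 1977.
\bibitem{WY26} C. Wang and Y. Yoshida. Stability dichotomies for Boolean constraint satisfaction problems. arXiv:2609.32357, 2026.
\bibitem{Zhu20} D. Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67(5), 2020.
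\end{thebibliography}

\end{document}
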